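\documentclass{llncs}
\usepackage{amsmath,amssymb,framed}
\newcommand{\veps}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gain}{\mathrm{gain}}
\newtheorem{fact}{Fact}

\begin{document}
\title{Optimal FPT Approximation for Metric $k$-Median/Means with Size and Colour Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Given clients $C$ and facility locations $L$ in a metric space, the $k$-median and $k$-means problems ask for $k$ facilities and an assignment of the clients that minimises the sum of distances or of squared distances. When the clusters must obey capacities, lower bounds or fairness conditions, the best ratios known in FPT time are $3+\veps$ and $9+\veps$. They improve to $2+\veps$ and $4+\veps$ when $C\subseteq L$ and the constraints do not depend on the facilities. We replace all four constants by optimal ones, using a single algorithm that outputs a list of candidate center sets. Our results are as follows.
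\begin{enumerate}
\item We obtain the ratios $1+2/e+\veps$ and $1+8/e+\veps$ under hard non-uniform capacities or lower bounds. No constraint is violated, and for fixed $\veps$ the running time is $k^{O(k)}n^{O(1)}$.
\item When $C\subseteq L$ and the constraints do not depend on the facilities, the ratios become $1+\ln2+\veps$ and $1+5\ln(8/5)+\veps$.
\item The same holds for constraints on how many clients of each of $t$ colours a cluster contains, with a list of size $(tk)^{O(tk)}n^{O(1)}$.
\item All four ratios are optimal under Gap-ETH. Unconditionally, any list that improves on the earlier constants needs size $2^{\Omega(tk)}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

We treat both objectives at once, in the terminology of Goyal, Jaiswal and Kumar~\cite{GJK20}.

\begin{definition}[$k$-service instance]
An instance consists of finite sets $C$ of clients and $L$ of facilities in a metric space $(\mathcal X,d)$, an integer $k$, and a real $\ell\ge1$. A \emph{clustering} $\C=(C_1,\dots,C_k)$ is an ordered partition of $C$ into non-empty sets. A \emph{center tuple} $F=(f_1,\dots,f_k)$ consists of distinct facilities. With $c(x,f)=d(x,f)^\ell$ and $\Phi(f,X)=\sum_{x\in X}c(x,f)$, the cost of the pair is $\Psi(F,\C)=\sum_i\Phi(f_i,C_i)$.
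\end{definition}
The cases $\ell=1,2$ are $k$-median and $k$-means. We put $n=|C|+|L|$ and regard $\ell$ as a constant. Distinct points may be at distance zero, so soft assignments are covered by copying facilities.

Many constraints ask how many clients of each kind a cluster has, and do not ask who they are. The next definition captures this.

\begin{definition}[Profile-constrained $k$-service problem]
The instance also has a colouring $\chi:C\to[t]$ and a \emph{rank} $u:L\to\mathbb R$. The \emph{profile} of $\C$ is the matrix $n_{g,i}=|C_i\cap\chi^{-1}(g)|$. Whether $(F,\C)$ is feasible depends only on the profile and on $u(f_1),\dots,u(f_k)$, and raising a rank preserves feasibility. The task is to minimise $\Psi(F,\C)$ over feasible pairs. A non-negative penalty depending on the profile may be added to the objective.
\end{definition}
For example, capacitated $k$-median has $t=1$, and $u(f)$ is the capacity of $f$. If a problem permits empty clusters, we try every subset of $[k]$ as the set of non-empty ones.

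The framework of~\cite{DX15,BJK18,GJK20} splits a constrained problem in two. A \emph{partition algorithm} finds the best feasible clustering for a given $F$. A \emph{list algorithm} finds a few center tuples, one of which is good for an unknown target clustering. The main theorem of~\cite{GJK20} gives a list of size $(k/\veps)^{O(k)}$ with ratio $3^\ell+\veps$, and with ratio $2^\ell+\veps$ if $C\subseteq L$. We will see that no short list does better if the target clustering itself must be served. It suffices, however, to serve some clustering with the same profile. Define
\[
\overline\Psi(F,\C)=\min\{\Psi(F,\C'):\ \C'\text{ has the same profile as }\C\}.
\]

\begin{definition}[List $k$-service problem with profiles]
A random list of center tuples has \emph{ratio} $\alpha$ if, for every fixed pair $(F^*,\C)$, with probability at least $1/2$ it contains a tuple $F$ such that
\[
\overline\Psi(F,\C)\le\alpha\cdot\Psi(F^*,\C)\qquad\text{and}\qquad u(f_i)\ge u(f_i^*)\ \text{ for all }i .
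\]
\end{definition}

\begin{theorem}\label{thm:reduce}
Running a partition algorithm on each tuple of a list of ratio $\alpha\ge1$, and keeping the best result, gives an $\alpha$-approximation for a profile-constrained problem with probability at least $1/2$.
\end{theorem}
\begin{proof}
Take an optimal pair $(F^*,\C)$ as the target. Let $F$ be the promised tuple and let $\C'$ attain $\overline\Psi(F,\C)$. Then $(F,\C')$ is feasible and has the same penalty as $(F^*,\C)$. The partition algorithm does at least as well on $F$.\qed
\end{proof}

\subsection{Our Results}
Our ratios are values of the convex function
\[
h(q)=(1-q)\,2^\ell+q\,3^\ell-(1-e^{-q})(3^\ell-1),\qquad 0\le q\le1 .
\]
Its minimum is at $q^*=\ln\frac{3^\ell-1}{3^\ell-2^\ell}\in(0,\ln2]$. Put
\[
\alpha_\ell=h(1)=1+\frac{3^\ell-1}{e},\qquad
\beta_\ell=h(q^*)=1+(3^\ell-2^\ell)\ln\frac{3^\ell-1}{3^\ell-2^\ell}.
\]
Note that $\alpha_\ell<3^\ell$ and $\beta_\ell<h(0)=2^\ell$.

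\begin{theorem}[Main Theorem]\label{thm:main}
Let $0<\veps\le1/2$ and $N=tk\,\veps^{-3}\log(1/\veps)$. There is a randomised algorithm that outputs a list of ratio $\alpha_\ell+\veps$ in time $(tk/\veps)^{O(N)}n^{O(1)}$. If $C\subseteq L$ and $u$ is constant, the ratio is $\beta_\ell+\veps$.
\end{theorem}

\begin{corollary}
Every profile-constrained $k$-median or $k$-means problem with an FPT partition algorithm has an FPT approximation, with parameters $k,t,\veps$, of ratio $1+2/e+\veps$ or $1+8/e+\veps$ respectively. If $C\subseteq L$ and $u$ is constant, the ratios are $1+\ln2+\veps$ and $1+5\ln(8/5)+\veps$.
\end{corollary}

Table~\ref{tab} lists applications, whose partition algorithms are in Appendix~\ref{sec:partition}. For $t=1$ and fixed $\veps$, our dependence on $k$ is $k^{O(k)}$, as in~\cite{GJK20}. The dependence on $\veps$ and $n$ is worse than theirs.

\begin{table}
\centering
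\begin{tabular}{|l|c|c|c|}\hline
\textbf{Problem}&\textbf{Parameters}&\textbf{Earlier}&\textbf{This paper}\\\hline
Hard non-uniform capacities&$k$&3, 9 \cite{CL19}&1.736, 3.944\\
Capacities and $m$ outliers&$k,m$&3, 9 \cite{DGI23}&1.736, 3.944\\
$r$-gather, $r$-capacity (*)&$k$&3, 9 \cite{GJK20}&1.736, 3.944\\
Semi-supervised (*)&$k$&3, 9 \cite{GJK20}&1.736, 3.944\\
Fair, $l$-diversity (*)&$k,t$&3, 9 \cite{BFS20,GJK20}&1.736, 3.944\\\hline
Problems (*) with $C\subseteq L$&as above&2, 4 \cite{GJK20}&1.694, 3.351\\\hline
\end{tabular}
\medskip
\caption{FPT ratios for $k$-median and $k$-means, rounded up and without the additive $\veps$.}\label{tab}
\end{table}

\subsection{Related Work}
Without constraints, Cohen-Addad, Gupta, Kumar, Lee and Li~\cite{CGK19} obtained the FPT ratios $1+2/e+\veps$ and $1+8/e+\veps$ and proved them optimal under Gap-ETH. Agrawal \emph{et al.}~\cite{AISX22} extended these ratios to outliers. Anand and Lee~\cite{AL24} obtained $1.546$ for unconstrained $k$-median when every point is a possible center. A recent preprint~\cite{Ope26} claims $1+2/e+\veps$ for unconstrained $k$-median in polynomial time; we do not use it.

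For capacitated $k$-median, the best polynomial-time ratio without violations is $O(\log k)$; see~\cite{DL26}. Adamczyk \emph{et al.}~\cite{ABM19} gave an FPT ratio of $7+\veps$, and Cohen-Addad and Li~\cite{CL19} improved it to $3+\veps$. That bound was later extended to fairness constraints~\cite{BFS20}, to outliers~\cite{DGI23}, and to all monotone symmetric norms~\cite{DLP26}. In the last setting $3$ is optimal because of the maximum norm, but this says nothing about sums. To our knowledge, no FPT ratio below $3$ was known for capacitated $k$-median in general metrics, even with uniform capacities.

\subsection{Our Techniques}
Consider $\ell=t=1$. As in~\cite{CGK19}, we find for each cluster a small ball $B_i$ containing $f_i^*$. Every facility of $B_i$ serves a client $x$ at cost at most a \emph{default} $D(x,i)$, and the defaults of the target clustering add up to about $3\,\OPT$. Without constraints, the saving over the defaults is submodular. Recovering a $1-1/e$ fraction of the optimal saving $2\,\OPT$ then gives $1+2/e$. With size constraints, a client may be able to enter a cluster only if another one leaves, and this argument fails.

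We let each cluster make \emph{offers}. An offer is a facility of $B_i$ together with a fractional set of clients that it claims. A client claimed several times goes to the claimant that saves most, so the saving is submodular again. The difficulty is to fill the places left by lost claims with unclaimed clients, at no more than the default cost of those claims. Using LP duality, we show that this is possible whenever the claimed sets resemble the target clusters under certain linear \emph{tests}, one for each vector of cluster prices.

Two observations make the tests affordable. First, optimal prices lie in a ball of constant radius in a suitable norm, so $2^{O(k)}$ tests suffice for fixed $\veps$. Second, the offers need to pass the tests only in aggregate. We enforce this with exponential weights, and then a constant number of sampled clients per offer is enough on average. One trial of the algorithm is shown below, and Appendix~\ref{sec:alg} gives the details.

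\begin{framed}
\noindent\texttt{Profile-List}$(Z,q)$, with $M=\lceil1/\veps\rceil$ and $Z$ a guess of the target cost
\begin{enumerate}
\item Choose balls $B_i$, defaults $D(\cdot,i)$ and budgets $\Delta_i$.
\item If $q<1$, choose a fallback facility $b_i$ for each cluster.
\item Build the family $\Theta$ of tests.
\item For $\lfloor qM\rfloor$ rounds, and for $i=1,\dots,k$ in each round, draw a fresh sample and compute one offer for cluster $i$.
\item Output all tuples in which each $f_i$ is a facility offered by cluster $i$ or, if $q<1$, the fallback $b_i$.
\end{enumerate}
\end{framed}

Several ingredients come from earlier work. Sampling from a rough solution together with a $D^\ell$-distribution is the method of~\cite{GJK20}. Colour coding~\cite{AYZ95} and choosing the facility of largest capacity are used as in~\cite{CL19}. The rounds are a discrete form of continuous greedy~\cite{CCPV11}, and the weights are pessimistic estimators in the sense of~\cite{Rag88}. Opening a client in place of a facility at random is from~\cite{AL24}. Our contribution is the price tests and their combination with the greedy process.

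\subsection{Matching Lower Bounds}
In the \emph{balanced} problem, every cluster has exactly $|C|/k$ clients. This is a special case of both the uniform $r$-capacity and the uniform $r$-gather problem. We adapt the reduction and the greedy completion of Guha and Khuller~\cite{GK99}. The bound $\alpha_\ell$ is the familiar one for the unconstrained problem; the new part is $\beta_\ell$.

\begin{theorem}\label{thm:hard}
Assume randomised Gap-ETH, and fix $\veps>0$ and a function $T$. No algorithm running in time $T(k)n^{o(k)}$ approximates the balanced problem within $\alpha_\ell-\veps$, or within $\beta_\ell-\veps$ on instances with $C\subseteq L$.
\end{theorem}
\begin{proof}
Manurangsi~\cite{Man20} proved the following under the same hypothesis. For every $\delta>0$, no algorithm with such a running time finds $k$ sets of a set system covering a $1-1/e+\delta$ fraction of the universe, even if some $k$ sets cover all of it.

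Take such a system, with at least $k$ sets and $m$ elements. By duplicating elements, assume $k\mid m$ and $2^\ell k/m\le\veps/4$. Partition the universe into $V_1,\dots,V_k$, where $V_i$ lies in the $i$-th set of a full cover. Say that $j\le k$ sets are \emph{$\delta$-ahead} if they cover a fraction at least $1-e^{-j/k}+\delta$. Each greedy step multiplies the uncovered fraction by at most $e^{-1/k}$. Hence such sets extend to $k$ sets covering a fraction $1-1/e+\delta/e$, and it suffices to find sets that are ahead by a constant.

Assume $\veps<1$ and let $\gamma=\veps/(4\cdot9^\ell)$. We may assume $k\ge8/\gamma$, since otherwise brute force takes polynomial time. We run the procedures of both cases below and keep the better result.

\smallskip\noindent\textbf{Case 1: $\sum_i(|V_i|-m/k)^+\ge\gamma m$.}
The $j$ parts larger than $m/k$ contain at least $(j/k+\gamma)m$ elements. While at most $\gamma m/2$ elements are covered, one of these parts has at least $(1+\gamma/2)m/k$ uncovered elements. So the first $s=\lfloor\gamma k/4\rfloor$ greedy sets cover a fraction at least $(1+\gamma/2)s/k$. As $s/k\ge\gamma/8$, they are $(\gamma^2/16)$-ahead.

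\smallskip\noindent\textbf{Case 2: $\sum_i(|V_i|-m/k)^+<\gamma m$.}
Let the elements be the clients and the sets be the facilities. For the second claim, the clients are facilities too. An element is at distance $1$ from the sets containing it and $3$ from the other sets. All remaining distances are $2$. This is a metric, and moving at most $\gamma m$ elements gives a balanced solution of cost at most $(1+3^\ell\gamma)m$.

An algorithm of ratio $\rho-\veps$, where $\rho$ is $\alpha_\ell$ or $\beta_\ell$, therefore returns a solution of cost at most $(\rho-3\veps/4)m$. Suppose that $qk$ of its centers are sets and that they cover a fraction $\varphi$. These centers serve exactly $qm$ clients, of which at most $\varphi m$ are at distance $1$. All but $k$ of the other clients are served at distance $2$. So the cost divided by $m$ is at least
\[
q3^\ell-(3^\ell-1)\varphi+(1-q)2^\ell-\veps/4=h(q)-(3^\ell-1)(\varphi-1+e^{-q})-\veps/4 .
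\]
We have $h(q)\ge\rho$, because $q=1$ for the first claim and $\beta_\ell=\min h$ for the second. Thus the chosen sets are $\veps/(2\cdot3^\ell)$-ahead.\qed
\end{proof}

The next bound needs no complexity assumption. It shows that for fixed $\veps$ the exponent in Theorem~\ref{thm:main} is optimal up to a factor $\log(tk)$.

\begin{theorem}\label{thm:size}
For every $\veps>0$ there are $s,t_0$ with the following property. For all multiples $k,t$ of $s$ with $t\ge t_0$, there is an instance with $t$ colours, constant $u$ and $n\le2k2^t$ on which every list of ratio $3^\ell-\veps$ has maximum size at least $\frac12\exp(tk/s^3)$. The same holds for ratio $2^\ell-\veps$ on an instance with $C\subseteq L$.
\end{theorem}
\begin{proof}
Take an integer $s>3^{\ell+1}/\veps$. The clients are the $m=tk/s$ pairs $(g,b)\in[t]\times[k/s]$, and $(g,b)$ has colour $g$. The facilities are $k$ copies of each subset of $[t]$ of size $t/s$, together with the clients for the second claim. The distance from $(g,b)$ to a subset is $1$ if the subset contains $g$, and $3$ otherwise. All remaining distances are $2$.

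Divide the cluster indices into $k/s$ blocks of size $s$. For each block $b$, partition $[t]$ uniformly at random into equal parts $T_i$ indexed by that block. Let $C_i=T_i\times\{b\}$, and let $f_i^*$ be the $i$-th copy of $T_i$. This target costs $m$.

Fix a tuple $F$, and read a client center as the empty set. In every clustering with the target profile, exactly $X=\sum_i|T_i\cap f_i|$ clients are served at distance $1$. Suppose first that each pair $(g,b)$ chose its index in block $b$ independently. Then $X$ would be a sum of $m$ independent indicators with mean at most $m/s$, and Hoeffding's inequality would give $\Pr[X\ge2m/s]\le\exp(-2m/s^2)$. Our distribution is this one conditioned on equal part sizes. That event has probability at least $(t+1)^{-k}$, as it is the most likely size vector. So $\Pr[X\ge2m/s]\le\exp(-tk/s^3)$ for large $t$.

If $X<2m/s$, the cost is at least $(1-2/s)3^\ell m$ in the first instance. In the second it is at least $(1-3/s)2^\ell m$, since at most $k\le m/s$ clients are centers. Both exceed what the stated ratios allow. A union bound over the list finishes the proof.\qed
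\end{proof}

A list for the problem of~\cite{GJK20} becomes a list in our sense once its center sets are ordered in all $k!$ ways. Letting $t$ grow, we see that their constants $3^\ell$ and $2^\ell$ are optimal among lists of size $T(k)n^{o(k)}$ for that problem. Some reassignment of the clients is therefore necessary.

\section{Conclusion and Open Problems}
Under Gap-ETH, the FPT approximation threshold for profile constraints is $\alpha_\ell$. It is $\beta_\ell$ when $C\subseteq L$ and the constraints do not depend on the facilities. We do not improve the ratios of~\cite{GJK20} for the chromatic and $l$-diversity problems with an unbounded number of colours. By Theorem~\ref{thm:size}, an improvement there cannot come from a list that handles all profiles. We also do not treat the fault-tolerant and uncertain variants, or streaming. It remains open whether the running time for capacitated $k$-median can be reduced to $2^{O(k)}n^{O(1)}$ for fixed $\veps$.

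\appendix
\section{Preliminaries}
Fix the target $(F^*,\C)$. Write $\OPT_i=\Phi(f_i^*,C_i)$ and $\OPT=\sum_i\OPT_i$, and fix a positive number $Z\ge\OPT$. We assume that every colour occurs and that $\veps$ is below a small constant depending on $\ell$. Let $H=2\cdot3^\ell$, and let $K=(tk\veps^{-1}\log n)^{O(1)}$ have a large enough constant exponent. Arithmetic operations take unit time. We start with a standard fact.

\begin{fact}\label{fact:A}
In polynomial time one can find $A\subseteq C\cup L$ with $|A|=O(k\log n)$ and $\sum_{x\in C}d(x,A)^\ell\le2\,\OPT$.
\end{fact}
\begin{proof}
Farthest-first traversal gives $k$ clients such that every client is within $2\max_xd(x,F^*)$ of one of them. Their cost is at most $2^\ell n\,\OPT$. Now repeatedly add the facility that lowers the cost most. By averaging over $F^*$, each step multiplies the excess over $\OPT$ by at most $1-1/k$. So $\lceil k\ln(2^\ell n)\rceil$ steps suffice.\qed
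\end{proof}

A \emph{site} is a client or a pair in $A\times[t]$, viewed as a point with a colour. For a site $x$, let $a(x)$ be a nearest point of $A$ and let $w(x)=d(x,a(x))^\ell$. The \emph{proxy} of a client $x$ is the site $\hat x=(a(x),\chi(x))$.

All samples come from the following distribution $Q$. With probability $1/2$, draw a client with probability proportional to $w$. Otherwise, or if $w\equiv0$, draw a uniform element of $(A\times[t])\cup\{\bot\}$, where $\bot$ is a null symbol. Then
\begin{equation}\label{eq:Q}
Q(x)\ge\frac{w(x)}{4Z}\ \text{ for clients }x,\qquad Q(y)\ge\frac1{4t|A|}\ \text{ for all other outcomes }y .
\end{equation}

\begin{lemma}\label{lem:hit}
Let $\eta=\veps^{\ell+1}/k$ and $\emptyset\ne X\subseteq C$. With probability at least $1/K$, a sample $y$ from $Q$ is a site with $|X|\,d(y,X)^\ell\le\eta Z$.
\end{lemma}
\begin{proof}
If $\sum_{x\in X}w(x)\ge\eta Z$, then $Q(X)\ge\eta/4$. Otherwise some $x\in X$ has $|X|w(x)\le\eta Z$, and the outcome $\hat x$ will do.\qed
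\end{proof}

We need cost bounds that change little when a client is replaced by its proxy. For a $1$-Lipschitz function $\delta:\mathcal X\to\mathbb R_{\ge0}$ and a site $x$, define
\[
\delta^\circ(x)=\begin{cases}\big((1+\veps)\,\delta(a(x))\big)^\ell&\text{if }d(x,a(x))\le\veps\,\delta(a(x)),\\ \delta(x)^\ell&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:snap}
Let $\kappa=(2/\veps)^\ell$. Every client $x$ satisfies $\delta(x)^\ell\le\delta^\circ(x)\le(1+O(\veps))\delta(x)^\ell$ and $|\delta^\circ(x)-\delta^\circ(\hat x)|\le\kappa w(x)$.
\end{lemma}
\begin{proof}
In the first case, $\delta(x)$ lies in $(1\pm\veps)\delta(a(x))$ and $\delta^\circ(x)=\delta^\circ(\hat x)$. In the second case, both $\delta(x)$ and $(1+\veps)\delta(a(x))$ are at most $2d(x,a(x))/\veps$.\qed
\end{proof}

\section{Algorithm for List $k$-Service}\label{sec:alg}
We use $q=1$ in general, and $q=q^*$ when $C\subseteq L$ and $u$ is constant. To \emph{guess} a value is to choose it uniformly from the stated range. A trial is abandoned if one of its instructions cannot be carried out.

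\subsection{Algorithm Description}
\paragraph{Line 1: defaults.}
Place each facility independently and uniformly in one of the classes $L_1,\dots,L_k$. Guess $\hat n_{g,i}\in\{0,1,2,4,\dots,2^{\lceil\log_2n\rceil}\}$ for all $g,i$, and put $\hat n_i=\sum_g\hat n_{g,i}$. For each $i$, draw a site $a_i$ from $Q$. Guess $R_i$ among the first $\lceil7k/\veps\rceil$ positive multiples of $\veps(Z/(k\hat n_i))^{1/\ell}$. Guess $\Delta_i$ among the positive multiples of $\veps Z/k$ up to $HZ$. Set
\[
B_i=\{f\in L_i:\ d(f,a_i)\le R_i\},\qquad D(\cdot,i)=\big(d(\cdot,a_i)+R_i\big)^\circ .
\]
Then $D>0$, and $c(x,f)\le D(x,i)$ for all $x\in C$ and $f\in B_i$.

\paragraph{Line 2: fallbacks.}
For each $i$, guess an integer between $1$ and $k/\veps$, and draw a multiset $Y_i$ of that many sites from $Q$. Let $b_i$ minimise $\sum_{y\in Y_i}d(y,f)^\ell$ over $f\in L_i$, and set $D_0(\cdot,i)=d(\cdot,b_i)^\circ$.

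\paragraph{Line 3: tests.}
The family $\Theta$ is given by Lemma~\ref{lem:tests} below. A test assigns a number $\theta(y,i)\in[0,D(y,i)]$ to each site $y$ and cluster index $i$. For $S\in[0,1]^C$, put $v_i(S,\theta)=\sum_xS(x)\theta(x,i)$. We identify a set with its indicator vector. Let
\[
\lambda=\frac{\ln|\Theta|+4k+k\ln M}{\veps Z},\qquad N_i=\lceil\lambda\Delta_i/\veps\rceil .
\]

\paragraph{Line 4: offers.}
An offer is a triple $o=(i,f,S)$ with $f\in B_i$ and $S\in[0,1]^C$. Let $p_o(x,z)=S(x)$ if $0\le z<D(x,i)-c(x,f)$, and let $p_o(x,z)=0$ otherwise. With the product taken over the offers made so far, define
\[
P(x,z)=\prod_{o'}\Big(1-\frac{p_{o'}(x,z)}M\Big),\qquad \gain(o)=\sum_{x\in C}\int_0^\infty P(x,z)\,p_o(x,z)\,dz .
\]
The gain is linear in $S$. The algorithm also keeps a weight $W^+(\theta)$ for each test, initially $1$.

A \emph{step} for cluster $i$ guesses a multiple $\gamma$ of $\veps Z/k$ in $[0,HZ]$ and draws $y_1,\dots,y_{N_i}$ from $Q$. It forms
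\[
\hat v(\theta)=\frac{\Delta_i}{N_i}\sum_{j=1}^{N_i}\frac{\theta(y_j,i)}{D(y_j,i)},\qquad
E^+(S,\theta)=e^{\lambda(\hat v(\theta)-v_i(S,\theta)-4\veps\Delta_i)},
\]
where $\bot$ contributes $0$. For each $f\in B_i$ it considers the following convex system in $S\in[0,1]^C$:
\begin{align}
\textstyle\sum_xS(x)D(x,i)&\le\Delta_i,\label{eq:s1}\\
\textstyle\sum_\theta W^+(\theta)E^+(S,\theta)&\textstyle\le3\sum_\theta W^+(\theta),\label{eq:s2}\\
\gain(i,f,S)&\ge\gamma.\label{eq:s3}
\end{align}
For each $f$, it either concludes correctly that the system is infeasible or finds a \emph{relaxed solution}. This is a vector $S$ satisfying~\eqref{eq:s1}, satisfying~\eqref{eq:s2} with $4$ in place of $3$, and satisfying~\eqref{eq:s3} with $\gamma-\veps Z/k$ in place of $\gamma$. Among the facilities for which a relaxed solution was found, the step takes one of largest rank and makes the offer $(i,f,S)$. It then multiplies each $W^+(\theta)$ by $1+E^+(S,\theta)/M$.

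The slack makes this task tractable. In the variables $S(x)D(x,i)/\Delta_i$ with the $\ell_1$ norm, the gain is $\Delta_i$-Lipschitz and the logarithm of the left side of~\eqref{eq:s2} is $\lambda\Delta_i$-Lipschitz. So inverse-polynomial accuracy suffices, and the ellipsoid method takes time $|\Theta|\cdot(n/\veps)^{O(1)}$.

\subsection{Analysis}
Write $\Delta=\sum_i\Delta_i$ and, when $q<1$, $\Lambda_i=\sum_{x\in C_i}D_0(x,i)$. Terms involving $\Lambda_i$ are absent when $q=1$. We want the first two lines of the algorithm to establish the following.

\begin{quote}\textbf{Property-I.} For all $g$ and $i$:
\begin{enumerate}
\item[(a)] $n_{g,i}\le\hat n_{g,i}\le2n_{g,i}$ and $f_i^*\in B_i$;
\item[(b)] $\Delta_i-\veps Z/k\le\sum_{x\in C_i}D(x,i)\le\Delta_i$, and $\Delta\le3^\ell\OPT+O(\veps Z)$;
\item[(c)] if $q<1$, then $\sum_i\Lambda_i\le2^\ell\OPT+O(\veps Z)$.
\end{enumerate}
\end{quote}
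For small $\veps$, this implies $\Delta+\sum_i\Lambda_i\le HZ$.

\begin{lemma}\label{lem:prop}
Property-I holds with probability at least $K^{-O(tk/\veps)}$.
\end{lemma}
\begin{proof}
We prove (a) and (b) here, and add (c) in Section~\ref{sec:CinL}. Let $X_i$ consist of the $\lceil\veps|C_i|\rceil$ clients of $C_i$ nearest to $f_i^*$. For each $x\in X_i$, at least $(1-\veps)|C_i|$ clients of $C_i$ are at least as far from $f_i^*$ as $x$ is. Hence $|C_i|c(x,f_i^*)\le\OPT_i/(1-\veps)$. By Lemma~\ref{lem:hit}, with probability at least $1/K$ we have $|C_i|d(a_i,X_i)^\ell\le\veps^\ell Z/k$, and then
\[
|C_i|^{1/\ell}d(a_i,f_i^*)\le\big(\OPT_i/(1-\veps)\big)^{1/\ell}+\veps(Z/k)^{1/\ell}.
\]
Suppose that the $\hat n_{g,i}$ are as in (a). The display shows that the guessing range of $R_i$ contains a value at least $d(a_i,f_i^*)$. Suppose that $R_i$ is the smallest such value. The rounding adds at most $\veps(Z/k)^{1/\ell}$ to the right side, so Minkowski's inequality gives
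\[
\Big(\sum_i|C_i|R_i^\ell\Big)^{1/\ell}\le\OPT^{1/\ell}+O(\veps)Z^{1/\ell}.
\]
Now $d(x,a_i)+R_i\le d(x,f_i^*)+2R_i$. By Minkowski's inequality and Lemma~\ref{lem:snap}, $\sum_i\sum_{x\in C_i}D(x,i)\le3^\ell\OPT+O(\veps Z)$. So (b) holds for a suitable guess of the $\Delta_i$. Each of the $O(tk)$ guesses is right with probability at least $1/K$. Finally, $f_i^*\in L_i$ for all $i$ with probability $k^{-k}$.\qed
\end{proof}

For $I\subseteq[k]$, call $F$ \emph{$I$-admissible} if $f_i\in B_i$ for $i\in I$ and $f_i=b_i$ for $i\notin I$. When $q=1$, only $I=[k]$ is considered. The facilities of such a tuple are distinct, since the classes $L_i$ are disjoint. The next lemma is the core of the proof. It bounds the constrained cost in terms of a partial assignment $\tau$ that need not respect the profile.

\begin{lemma}\label{lem:tests}
In time $(k/\veps)^{O(tk)}n^{O(1)}$ one can build a family $\Theta$ of $(1/\veps)^{O(tk)}$ tests with the following properties.
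\begin{enumerate}
\item[(i)] $0\le\theta(y,i)\le D(y,i)$ for all sites $y$, and $|\theta(x,i)-\theta(\hat x,i)|\le2\kappa w(x)$ for all clients $x$.
\item[(ii)] Assume Property-I. For every $I$-admissible $F$ there is a test $\theta$ such that, for all $\tau:C\times I\to\mathbb R_{\ge0}$ with $\sum_i\tau(x,i)\le1$ for each $x$,
\[
\overline\Psi(F,\C)\le\sum_{i\notin I}\Lambda_i+\sum_{i\in I}v_i(C_i,\theta)-\sum_{x,i}\tau(x,i)\big(\theta(x,i)-c(x,f_i)\big)+O(\veps Z).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Construction.} Let $J_g=\{i:\hat n_{g,i}>0\}$. Enumerate the set $I$, and enumerate positive integers $\mu_{g,i}$, for $i\in J_g$, whose total is at most $(1+2H)tk$. There are $2^{O(tk)}$ choices. Let $D^I(\cdot,i)$ be $D(\cdot,i)$ for $i\in I$ and $D_0(\cdot,i)$ otherwise. For a site $y$ of colour $g$ and $i,j\in J_g$, put
\[
\rho_{g,i}=\frac{\mu_{g,i}Z}{tk\,\hat n_{g,i}},\qquad s_i(y)=D^I(y,i)+\rho_{g,i},\qquad \omega_{ij}=\min_{x\in\chi^{-1}(g)}\big(s_i(x)+s_j(x)\big).
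\]
Then $\|\pi\|=\max_{i\ne j}|\pi_i-\pi_j|/\omega_{ij}$ is a norm on $\mathbb R^{J_g}$ modulo constant vectors.

We build an $\veps$-net for the ball of radius $3^{\ell-1}$ in this norm. Take a minimum spanning tree of $J_g$ under $\omega$. Consider the vectors of norm at most $3^\ell$ whose difference along each tree edge $ij$ is a multiple of $\veps\omega_{ij}/(2k)$. There are $(k/\veps)^{O(k)}$ of them. Every point of the ball is within $\veps/2$ of one of them, because all edges on the tree path from $i$ to $j$ have weight at most $\omega_{ij}$. Keep a maximal $(\veps/2)$-separated subset. This is the required net, and by comparing volumes it has at most $(1+4\cdot3^\ell/\veps)^k$ points.

Each choice of one net point $\tilde\pi$ per colour defines a test. For $y$ of colour $g$ and $i\in J_g$, let
\[
\tilde\theta(y,i)=\min_{j\in J_g}\big(D^I(y,j)+\veps s_j(y)+\tilde\pi_j\big)-\tilde\pi_i-\veps s_i(y).
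\]
Set $\theta(y,i)=\max\{0,\tilde\theta(y,i)\}$ if $i\in I\cap J_g$, and $\theta(y,i)=0$ otherwise. Taking $j=i$ shows $\tilde\theta(y,i)\le D^I(y,i)$. By Lemma~\ref{lem:snap}, replacing $x$ by $\hat x$ changes $\tilde\theta$ by at most $(1+2\veps)\kappa w(x)$. This proves (i).

\smallskip\noindent\emph{Optimal prices lie in the ball.} Let $F$ be $I$-admissible, so that $c(x,f_i)\le D^I(x,i)$ for all $x,i$. In particular $\overline\Psi(F,\C)\le\Psi(F,\C)\le HZ$. Let $\C'$ attain $\overline\Psi(F,\C)$. For each colour $g$, the clustering $\C'$ solves a transportation problem. By LP duality there are prices $(\pi_i)_{i\in J_g}$ such that every $x\in C_i'$ of colour $g$ satisfies
\[
c(x,f_i)+\pi_i=V(x):=\min_{j\in J_g}\big(c(x,f_j)+\pi_j\big).
\]
We suppress the dependence of $\pi$ on the colour. For $i\in J_g$, let $y_{g,i}$ be the client of colour $g$ in $C_i'$ nearest to $f_i$. Take $\mu_{g,i}=1+\lfloor tk\,\hat n_{g,i}\,c(y_{g,i},f_i)/Z\rfloor$. Since $\sum_{g,i}\hat n_{g,i}c(y_{g,i},f_i)\le2HZ$, this is one of the enumerated choices. It satisfies
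\begin{equation}\label{eq:rho}
c(y_{g,i},f_i)\le\rho_{g,i},\qquad\sum_{g,i}n_{g,i}\rho_{g,i}\le(1+2H)Z .
\end{equation}
For $i,j\in J_g$ and every client $x$ of colour $g$, the triangle inequality gives
\begin{align*}
\pi_i-\pi_j\le c(y_{g,i},f_j)&\le3^{\ell-1}\big(c(y_{g,i},f_i)+c(x,f_i)+c(x,f_j)\big)\\
&\le3^{\ell-1}\big(s_i(x)+s_j(x)\big).
\end{align*}
Hence $\|\pi\|\le3^{\ell-1}$. For each colour choose a net point with $\|\tilde\pi-\pi\|\le\veps$, and let $\theta$ be the resulting test.

\smallskip\noindent\emph{The cost bound.} Fix a client $x$ of colour $g$. The intervals with center $\tilde\pi_j-\pi_j$ and radius $\veps s_j(x)$, for $j\in J_g$, intersect pairwise by the definition of the norm. So they have a common point $\xi(x)$. Let
\[
U(x)=\min_{j\in J_g}\big(D^I(x,j)+\veps s_j(x)+\tilde\pi_j\big)-\xi(x).
\]
From $|\tilde\pi_j-\pi_j-\xi(x)|\le\veps s_j(x)$ we get $U(x)\ge V(x)$ and, for $i\in J_g$,
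\begin{equation}\label{eq:sand}
U(x)-\pi_i-2\veps s_i(x)\le\tilde\theta(x,i)\le U(x)-\pi_i .
\end{equation}
It follows that $\theta(x,i)-c(x,f_i)\le U(x)-V(x)$ for every $i$. Indeed, if $\theta(x,i)=0$ the left side is at most $0$. Otherwise use~\eqref{eq:sand} and $V(x)\le c(x,f_i)+\pi_i$. Therefore
\begin{equation}\label{eq:tau}
\sum_i\tau(x,i)\big(\theta(x,i)-c(x,f_i)\big)\le U(x)-V(x).
\end{equation}
Since $\C'$ and $\C$ have the same profile, they pay the same total price. Thus
\[
\overline\Psi(F,\C)=\sum_i\sum_{x\in C_i}\big(V(x)-\pi_i\big)=\sum_i\sum_{x\in C_i}\big(U(x)-\pi_i\big)-\sum_x\big(U(x)-V(x)\big).
\]
Apply~\eqref{eq:tau} to the last sum. In the sum before it, use $U(x)-\pi_i\le\tilde\theta(x,i)+2\veps s_i(x)$, where $\tilde\theta(x,i)$ is at most $\theta(x,i)$ for $i\in I$ and at most $D_0(x,i)$ for $i\notin I$. Finally, $\sum_i\sum_{x\in C_i}s_i(x)\le(1+3H)Z$ by~\eqref{eq:rho}. This proves (ii).\qed
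\end{proof}

From now on we assume Property-I. For the analysis we keep a second weight $W^-(\theta)$, initially $1$. A step for cluster $i$ multiplies it by $1+E^-(\theta)/M$, where
\[
E^-(\theta)=e^{\lambda(v_i(C_i,\theta)-\hat v(\theta)-4\veps\Delta_i)} .
\]
Let $o_i^*=(i,f_i^*,C_i)$. Call the step \emph{good} if, with the values of $W^\pm$ and $P$ at its start, the following three conditions hold:
\begin{itemize}
\item $S=C_i$ satisfies~\eqref{eq:s2};
\item $\sum_\theta W^-(\theta)E^-(\theta)\le3\sum_\theta W^-(\theta)$;
\item $\gamma\le\gain(o_i^*)<\gamma+\veps Z/k$.
\end{itemize}
In a good step, the system for $f_i^*$ is feasible. The step therefore makes an offer $o=(i,f,S)$ with
\begin{equation}\label{eq:good}
u(f)\ge u(f_i^*),\qquad\gain(o)\ge\gain(o_i^*)-2\veps Z/k .
\end{equation}

\begin{lemma}\label{lem:good}
Given any history, a step for cluster $i$ is good with probability at least $K^{-N_i-1}/3$.
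\end{lemma}
\begin{proof}
As $0\le\gain(o_i^*)\le\Delta_i$, the guess of $\gamma$ is right with probability at least $1/K$. For the samples, we compare $Q$ with an ideal distribution $\nu$. Pick $x\in C_i$ with probability $D(x,i)/\Delta_i$, and pick $\bot$ with the remaining probability. Then replace $x$ by $\hat x$ if $\kappa w(x)\le\veps D(x,i)$. A client that is not replaced has probability less than $\kappa kw(x)/(\veps^2Z)$. So~\eqref{eq:Q} gives $\nu\le KQ$ pointwise.

Suppose that the samples come from $\nu$. For a replaced client, Lemmas~\ref{lem:snap} and~\ref{lem:tests}(i) give
\[
\left|\frac{\theta(x,i)}{D(x,i)}-\frac{\theta(\hat x,i)}{D(\hat x,i)}\right|\le\frac{|\theta(x,i)-\theta(\hat x,i)|+|D(x,i)-D(\hat x,i)|}{D(x,i)}\le3\veps .
\]
Hence $|\E\hat v(\theta)-v_i(C_i,\theta)|\le3\veps\Delta_i$. The $N_i$ summands of $\hat v(\theta)$ are independent and lie in $[0,\Delta_i/N_i]$. By Hoeffding's lemma,
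\[
\E\,e^{\pm\lambda(\hat v(\theta)-\E\hat v(\theta))}\le e^{\lambda^2\Delta_i^2/(8N_i)}\le e^{\lambda\veps\Delta_i}.
\]
So $E^+(C_i,\theta)$ and $E^-(\theta)$ have expectation at most $1$. The weights are fixed by the history. By Markov's inequality, each of the first two conditions fails with probability at most $1/3$. Both hold with probability at least $1/3$ under $\nu$, and hence at least $K^{-N_i}/3$ under $Q$.\qed
\end{proof}

The next three lemmas assume that all steps are good.

\begin{lemma}\label{lem:balance}
Let $\mathcal O$ be a set of offers made by the algorithm, at most one per cluster. Every test $\theta$ satisfies $\sum_{(i,f,S)\in\mathcal O}\big(v_i(C_i,\theta)-v_i(S,\theta)\big)\le O(\veps Z)$.
\end{lemma}
\begin{proof}
There are at most $kM$ steps, and each multiplies $\sum_\theta W^+(\theta)$ and $\sum_\theta W^-(\theta)$ by at most $1+4/M$. So every final weight is at most $|\Theta|e^{4k}$. On the other hand, the final $W^\pm(\theta)$ is at least $M^{-k}$ times the product of the numbers $E^\pm$ over the steps that made the offers in $\mathcal O$. Each of these two products is therefore at most $|\Theta|e^{4k}M^k=e^{\lambda\veps Z}$. When we multiply them, the estimates $\hat v$ cancel. Taking logarithms bounds the sum in the lemma by $2\veps Z+8\veps\Delta$.\qed
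\end{proof}

\begin{lemma}\label{lem:saving}
Let $G=\sum_x\int_0^\infty(1-P(x,z))\,dz$. At the end of the trial, $G\ge(1-e^{-q})(\Delta-\OPT)-O(\veps Z)$.
\end{lemma}
\begin{proof}
Let $G_j$ be the value of $G$ after round $j$, so $G_0=0$. Let
\[
G^*=\sum_i\sum_{x\in C_i}\big(D(x,i)-c(x,f_i^*)\big)\ge\Delta-\OPT-\veps Z .
\]
Since the $C_i$ are disjoint, $\sum_i\gain(o_i^*)\ge G^*-G$ at every moment. Making an offer $o$ raises $G$ by $\gain(o)/M$, and gains only decrease over time. So~\eqref{eq:good} gives
\[
M(G_j-G_{j-1})\ge G^*-G_j-2\veps Z .
\]
By induction, $G_j\ge\big(1-(1+1/M)^{-j}\big)(G^*-2\veps Z)$. For $j=\lfloor qM\rfloor$ the first factor is $1-e^{-q}\pm O(\veps)$, and $0\le G^*\le HZ$.\qed
\end{proof}

\begin{lemma}\label{lem:round}
The trial outputs a tuple $F$ with $\overline\Psi(F,\C)\le h(q)\,\OPT+O(\veps Z)$.
\end{lemma}
\begin{proof}
Independently for each $i$, select each offer of cluster $i$ with probability $1/M$, and select the fallback with the remaining probability. Let $I$ be the set of clusters that select an offer, and write these offers as $(i,f_i,S_i)$. The resulting tuple $F$ is $I$-admissible and is among those output.

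Now let each $i\in I$ claim each client $x$ independently with probability $S_i(x)$. Give $x$ to a claimant with the largest saving $D(x,i)-c(x,f_i)$, if there is a claimant. Let $\tau(x,i)$ be the probability that $x$ goes to $i$, given the selection. Then $\tau(x,i)\le S_i(x)$ and $\sum_i\tau(x,i)\le1$.

Take the test $\theta$ that Lemma~\ref{lem:tests}(ii) provides for $F$. Lemma~\ref{lem:balance} holds for all tests, so we may replace $\sum_{i\in I}v_i(C_i,\theta)$ by $\sum_{i\in I}v_i(S_i,\theta)$. Using $\theta\le D$ and then~\eqref{eq:s1}, we get
\begin{align*}
\overline\Psi(F,\C)&\le\sum_{i\notin I}\Lambda_i+\sum_{i\in I}\sum_x\Big[\big(S_i(x)-\tau(x,i)\big)\theta(x,i)+\tau(x,i)c(x,f_i)\Big]+O(\veps Z)\\
&\le\sum_{i\notin I}\Lambda_i+\sum_{i\in I}\Delta_i-\sum_{x,i}\tau(x,i)\big(D(x,i)-c(x,f_i)\big)+O(\veps Z).
\end{align*}
Over both the selection and the claims, the probability that $x$ receives no claim with saving above $z$ is
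\[
\prod_i\Big(1-\frac1M\sum_{o\text{ made by }i}p_o(x,z)\Big)\le P(x,z).
\]
So the subtracted sum has expectation at least $G$. Also $\Pr[i\in I]=q\pm O(\veps)$. By Lemma~\ref{lem:saving},
\[
\E\,\overline\Psi(F,\C)\le(1-q)\sum_i\Lambda_i+(q-1+e^{-q})\Delta+(1-e^{-q})\OPT+O(\veps Z).
\]
The coefficients are non-negative, so Property-I bounds this by $h(q)\OPT+O(\veps Z)$. Some selection is no worse than the expectation.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
Under Property-I, $\sum_iN_i\le k+\lambda HZ/\veps=O(tk\veps^{-2}\log(1/\veps))$. There are at most $M$ rounds. By Lemmas~\ref{lem:prop} and~\ref{lem:good}, a trial has Property-I and only good steps with probability at least $K^{-O(N)}$. Such a trial outputs the tuple of Lemma~\ref{lem:round}. That tuple meets the rank condition by~\eqref{eq:good}, since fallbacks are used only when $u$ is constant.

We run $K^{O(N)}$ trials for $Z=1$ and for each positive $Z=2^jc(x,f)$, where $x\in C$, $f\in L$ and $0\le j\le\lceil\log_2n\rceil$. The list is the union of their outputs. If $\OPT>0$, one of these values lies in $[\OPT,2\,\OPT]$, and the ratio is $h(q)+O(\veps)$. If $\OPT=0$, consider the smallest positive $c(x,f)$ as $Z$, or $Z=1$ if there is none. A cost of $O(\veps Z)<Z$ must then be zero.

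A trial takes time $(k/\veps)^{O(tk)}n^{O(1)}$. The inequality $(\ln n)^j\le j!\,n$ gives $K^{O(N)}\le(tk/\veps)^{O(N)}n$. Dividing $\veps$ by a constant completes the proof.\qed
\end{proof}

\subsection{Analysis for $C\subseteq L$}\label{sec:CinL}
It remains to establish Property-I(c) in Lemma~\ref{lem:prop}. Some care is needed because a client may itself be a center of $F^*$. Call $C_i$ \emph{crowded} if more than $\veps|C_i|$ of its clients belong to $F^*$. The crowded clusters have fewer than $k/\veps$ clients in total.

\smallskip\noindent\textbf{Case 1: $C_i$ is not crowded.}
Let $X_i'$ consist of the $\lceil\veps|C_i|\rceil$ clients of $C_i\setminus F^*$ nearest to $f_i^*$. As before, each $x\in X_i'$ satisfies $|C_i|c(x,f_i^*)\le\OPT_i/(1-2\veps)$. Put $z_i=\veps(Z/k)^{1/\ell}$. We require that $Y_i=\{y\}$, that some $x_i\in X_i'$ has $|C_i|d(y,x_i)^\ell\le z_i^\ell$, and that $x_i\in L_i$. Then $d(y,b_i)\le d(y,x_i)$, so every client $x$ satisfies
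\[
d(x,b_i)\le d(x,f_i^*)+d(f_i^*,x_i)+2d(x_i,y).
\]
Minkowski's inequality gives
\begin{equation}\label{eq:fallback}
\Phi(b_i,C_i)^{1/\ell}\le(2+O(\veps))\,\OPT_i^{1/\ell}+2z_i .
\end{equation}

\noindent\textbf{Case 2: $C_i$ is crowded.}
We require that $Y_i$ consists of one site $y_x$ for each $x\in C_i$, with $d(x,y_x)^\ell\le\eta Z$. Put $z_i=(|C_i|\eta Z)^{1/\ell}$. Since $f_i^*\in L_i$, the facility $b_i$ serves $Y_i$ at least as cheaply as $f_i^*$ does. Two applications of Minkowski's inequality give $\Phi(b_i,C_i)^{1/\ell}\le\OPT_i^{1/\ell}+2z_i$. So~\eqref{eq:fallback} holds here too.

\smallskip
We have $\sum_iz_i^\ell\le2\veps^\ell Z$. Part (c) now follows from~\eqref{eq:fallback}, Minkowski's inequality over $i$, and Lemma~\ref{lem:snap}.

The requirements on the $Y_i$ involve $k$ guesses and at most $k+k/\veps$ samples. By Lemma~\ref{lem:hit}, each succeeds with probability at least $1/K$, independently of the choices used for (a) and (b). The points $f_i^*$ and $x_i$ are all distinct, and the classes $L_i$ are independent of the samples. So all these points fall in their required classes with probability at least $k^{-2k}$. This completes the proof of Lemma~\ref{lem:prop}.

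\section{Partition Algorithms}\label{sec:partition}
We check that the problems of Table~\ref{tab} fit Theorem~\ref{thm:reduce}.

\paragraph{Size bounds.}
Take $t=1$. For bounds on the clusters, as in the $r$-gather and $r$-capacity problems, $u$ is constant. For capacities on the facilities, $u(f)$ is the capacity. For lower bounds on the facilities, $u(f)$ is minus the lower bound. In each case the partition problem is a minimum-cost flow.

\paragraph{Fairness and $l$-diversity.}
These constraints bound the fraction of each colour in each cluster, so they are linear inequalities in the profile. As in~\cite{BFS20}, use $tk$ integer variables for the profile and continuous variables for the assignment. The mixed integer program is solvable in FPT time~\cite{Len83}. Given the profile, a flow computation yields an integral assignment of the same cost.

\paragraph{Semi-supervised clustering.}
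Colour each client by its class in the given clustering, so $t=k$. The set-difference penalty depends only on the profile. To partition, try all $k!$ matchings between classes and clusters. For a fixed matching the objective is a sum over the clients, and each client takes its cheapest cluster.

\paragraph{Capacities with $m$ outliers.}
Add a dummy facility at each client, with rank below that of every real facility. View the outliers as $m$ further singleton clusters, served by dummies at cost zero. Apply Theorem~\ref{thm:main} with $k+m$ clusters. In the promised tuple, the first $k$ centers are real and have enough capacity, and discarding the last $m$ clusters cannot increase the cost. Given these $k$ centers, the partition problem is a minimum-cost flow with a free sink of capacity $m$.

\end{document}
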